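# The Gutzwiller trace formula up to times of order 1/h

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a semiclassical Schrödinger operator with an Anosov energy level, we prove the Gutzwiller trace formula with a remainder that is explicit in the time $T$ and in the order of the expansion. For real-analytic data the formula holds for $T\le c/h$ with error $O(e^{-c/h})$. With two degrees of freedom, this is a fixed fraction of the Heisenberg time. For smooth data it holds to any order in $h$ up to any multiple of $\log(1/h)$. Earlier results for flows stop at a small multiple of $\log(1/h)$.

## 1. Introduction

### 1.1 Known results

The Gutzwiller formula expresses $\operatorname{Tr}\big(A\chi(P)f((E-P)/h)\big)$, where $\operatorname{supp}\hat f\subset[-T,T]$, as a Weyl term plus a sum over closed classical orbits. Combescure, Ralston and Robert [CRR, Theorem 2.3] prove it modulo $O(h^\infty)$ for nondegenerate orbits and **fixed** $T$. See also [DG, Me, PU, SZ]. The formula resolves the spectrum at scale $h/T$, so one wants $T$ to grow as $h\to0$.

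For chaotic systems, apart from exactly solvable ones such as Selberg's, the best results I know are the following.

- Jakobson–Polterovich–Toth [JPT] (negatively curved surfaces) and Schenck [Sc] (hyperbolic trapped sets) reach small logarithmic times.
- Moy [Mo, Theorem 1.1] treats Anosov energy levels of pseudodifferential operators on closed manifolds, including $h$-dependent perturbations. He reaches $T\le\mathfrak c\log(1/h)$ for some $\mathfrak c>0$, with error $O(h^\varepsilon)$ after the leading orbit terms.
- Faure [Fa] reaches any multiple of $\log(1/h)$, to any order in $h$, for quantized Anosov *maps* of the 2-torus. He names a semiclassical description up to the Heisenberg time as a major goal of the subject.

### 1.2 Results

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $V\in C^\infty(M;\mathbb R)$. Put
$$P=-h^2\Delta+V,\qquad H=|\xi|^2+V,\qquad \Sigma_E=H^{-1}(E).$$

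**Assumption.** $E_0>\max V$, and the Hamiltonian flow on $\Sigma_{E_0}$ is Anosov.

This holds, for example, for every negatively curved $g$ and every $V$ when $E_0$ is large. The inequality $E_0>\max V$ is no restriction. On an Anosov level the weak unstable bundle is transverse to the vertical [PP], whereas at a turning point the Hamiltonian field is vertical. This is also why we work on a closed manifold rather than on $\mathbb R^n$.

The observable is $A=\sum_{j=0}^m h^jA_j$, where $A_j$ is a differential operator of order at most $j$ with smooth coefficients. Its semiclassical principal symbol is $\sigma_A$. The **analytic case** is the one in which $M,g,V,A_j$ are real-analytic. The general case is called the **smooth case**.

As in [CRR], a *closed orbit* $\gamma$ is a periodic trajectory together with one of its periods $T_\gamma\ne0$, so repetitions and negative periods are included. Let $T_\gamma^\#>0$ be the primitive period and $\mathcal P_\gamma$ the linearized Poincaré map. Put
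$$S_\gamma=\int_0^{T_\gamma}\xi\cdot\dot x\,dt,\qquad d_\gamma=|\det(1-\mathcal P_\gamma)|^{-1/2}.$$

**Theorem 1.** There are an interval $I=[E_0-\delta,E_0+\delta]$ and constants $\Lambda,N,K_0$ with the following properties. The closed orbits of energy $E_0$ continue smoothly to $E\in I$, and this gives all closed orbits of those energies. There are smooth functions $c_j,c_{\gamma,j}$ on $I$, independent of $h$, such that (a) and (b) hold.

**(a)** The coefficients satisfy
$$c_0=(2\pi)^{-n}\int\sigma_A\,\delta(H-E)\,dx\,d\xi,\qquad c_{\gamma,0}=d_\gamma\int_0^{T_\gamma^\#}\sigma_A(\gamma(t))\,dt,\tag{1.1}$$
$$|c_j|\le C^{j+1}j!,\qquad |c_{\gamma,j}|\le C^{j+1}(j+|T_\gamma|)^j\,T_\gamma^\#d_\gamma.\tag{1.2}$$

**(b)** Put
$$\rho_{K,T}(E)=h^{-n}\sum_{j=0}^Kh^jc_j(E)+\frac1{2\pi h}\sum_{|T_\gamma(E_0)|\le2T}e^{iS_\gamma(E)/h}\sum_{j=0}^Kh^jc_{\gamma,j}(E).$$
Let $K\ge K_0$ be an integer, let $D\ge K$, and suppose $CDh\le1$. Let $\chi$ be smooth and supported in $I$, with $|\chi^{(j)}|\le D^j$ for $0\le j\le K$. Then for all $T\ge1$ and $|t|\le T$,
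$$\Big|\operatorname{Tr}\big(A\chi(P)e^{-itP/h}\big)-\int\chi(E)e^{-itE/h}\rho_{K,T}(E)\,dE\Big|\le h^{-N}e^{\Lambda T}(CDh)^K.\tag{1.3}$$

In the smooth case $C$ may depend on $j$ in (a) and on $K$ in (b). **In the analytic case $C$ is a single constant.**

For $\hat f\in L^1$ supported in $[-T,T]$ and $E\in\mathbb R$, set
$$\mathrm{Err}=\operatorname{Tr}\Big(A\chi(P)f\Big(\frac{E-P}h\Big)\Big)-\int\chi(E')f\Big(\frac{E-E'}h\Big)\rho_{K,T}(E')\,dE'.$$

**Corollary 2.** The following hold for small $h$, with constants $c,\epsilon>0$ independent of $h,T,E,f$.

1. *Analytic case.* Let $I'$ be a compact interval in the interior of $I$. There are cutoffs $\chi=\chi_h$, equal to $1$ on $I'$, such that for $K=\lfloor\epsilon/h\rfloor$,
$$|\mathrm{Err}|\le e^{-c/h}\|\hat f\|_{L^1}\qquad\text{for }1\le T\le c/h.$$
2. *Analytic case, fixed cutoff.* If $\chi$ is Gevrey of order $s>1$ and $K=\lfloor\epsilon h^{-1/s}\rfloor$, then $|\mathrm{Err}|\le e^{-ch^{-1/s}}\|\hat f\|_{L^1}$ for $1\le T\le ch^{-1/s}$.
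3. *Smooth case.* Fix $\chi$ and any $B,B'>0$. For any fixed $K\ge\max(K_0,N+\Lambda B+B')$, we have $\mathrm{Err}=O(h^{B'})\|\hat f\|_{L^1}$ for $1\le T\le B\log(1/h)$.

*Proof.* By Fourier inversion, $|\mathrm{Err}|$ is at most $\|\hat f\|_{L^1}$ times the right side of (1.3). This gives 3.

For 1, convolve an indicator function with $K$ mollifiers whose width is a small multiple of $1/K$. The result is an Ehrenpreis cutoff, for which $D=C_1K$ is admissible (cf. [Hö, Theorem 1.4.2]). For 2, after multiplying $\chi$ by a constant, $D=C_1K^s$ is admissible. In both cases choose $\epsilon$ so that $CDh\le1/e$. The right side of (1.3) is then at most $h^{-N}e^{\Lambda T-K}$. ∎

**Remarks.**

- For fixed $T$ and smooth $\hat f$, substituting $E'=E+hu$ and expanding in $h$ gives an expansion of the form in [CRR]. The Maslov indices vanish in this setting.
- For $n=2$ the Heisenberg time, $2\pi h$ times the mean density of states, is $\operatorname{Area}(M)/(2h)$. Part 1 reaches a fixed fraction of it. The fraction is small, and I do not claim that individual eigenvalues are resolved.
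- In the analytic case with $K,|T_\gamma|\le c/h$, (1.2) shows that the full amplitude of $\gamma$ is $c_{\gamma,0}+O(h|T_\gamma|)T_\gamma^\#d_\gamma$. This size is sharp. On a hyperbolic surface with $V=0$, Selberg's formula has the phase $S_\gamma/h-hT_\gamma/4+\cdots$.
- The gain is in the time range and the remainder. For their shorter times, [CRR] and [Mo] allow more general operators, and [CRR] needs only nondegenerate orbits.

### 1.3 Method

We build an approximate Green function on the universal cover from Hadamard's parametrix, as in [Bé, JPT]. The main step is Proposition 7. At distance $\ell$, the $k$-th WKB coefficient divided by the leading one is at most $C^k(k+\ell)^k$, on a complex neighbourhood independent of $k$ and $\ell$. Cauchy's inequalities shrink the domain of holomorphy, but hyperbolicity restores it after each segment of fixed length.

Hyperbolicity has been used to control smooth WKB amplitudes for logarithmic times in [AN, NZ], and normal form coefficients in [Fa]. The analytic tools are Nagumo's weighted Cauchy estimate, formal norms in the spirit of [BK, Sj], and Ehrenpreis cutoffs.

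## 2. Preliminaries

### 2.1 Geometry

Put $W=E-V$ and $g_E=Wg$. Orbits in $\Sigma_E$ project to $g_E$-geodesics, with arclength $ds=\xi\cdot dx=2W\,dt$. We use three standard facts.

- Time changes and small perturbations of Anosov flows are Anosov [KH, §17.4]. So $g_E$ has Anosov geodesic flow for $E\in I$, if $I$ is small.
- Such a metric has no conjugate points, and its stable and unstable bundles are transverse to the vertical [Kl].
- *Closing lemma* [Bo]. Given $\epsilon>0$, every sufficiently long orbit segment with sufficiently close endpoints is $\epsilon$-shadowed by a periodic orbit, with a period within $\epsilon$ of the length of the segment.

Let $X$ be the universal cover of $M$ and $\Gamma$ the deck group. Two points of $X$ are joined by a unique $g_E$-geodesic, of length $r(E,x,y)$. Put
$$\ell=r(E_0,x,y),\qquad\tau=\partial_Er(E_0,x,y).$$
By the first variation formula, $\partial_Er=\int ds/(2W)$ is the travel time. Hence $\tau\asymp\ell$. The symbols $\nabla,\Delta,dy,\delta_y$ refer to $g$.

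### 2.2 Conventions

Constants $C,c>0$ never depend on $h,t,T,D,\chi$, the energy, the points or the orbit. In the smooth case they may depend on the integers $K,j,k,\dots$ occurring in an estimate. In the analytic case they may not. We increase $\Lambda,N$ and shrink $I$ finitely many times, always independently of $K$.

Let $u$ be a function of $E$ and of points of $X$, written in $g_{E_0}$-normal coordinates at the points considered. We write $u\in\mathcal S(B)$ if:

- in the smooth case, $|\partial^\beta u|\le C_\beta B$ for all $\beta$;
- in the analytic case, $u$ extends holomorphically to a complex ball of fixed radius about each point, and $|u|\le CB$ there.

Fix an even integer $m_1>m+n/2$, and put $K_0=m_1+n+2$. We assume $K_0\le K\le D\le(Ch)^{-1}$ with $C$ large. A number is **negligible** if it is bounded by
$$\mathcal R=h^{-N}e^{\Lambda T}(CDh)^K.$$
A function of $(E,x,y)$ is negligible if its derivatives in $(E,x)$ of order at most $m_1+2$ are negligible.

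Put $[u]_p=\max_{|\beta|\le p}\sup|\partial^\beta u|/\beta!$. The hypothesis on $\chi$ gives
$$[\chi]_K\le(eD/K)^K.\tag{2.1}$$
Fix an Ehrenpreis cutoff $\theta\in C^\infty(\mathbb R;[0,1])$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\theta^{(j)}|\le(CK)^j$ for $j\le3K$. Then $[\theta]_{3K}\le C^K$.

We also need **Nagumo's inequality**. Let $\mathsf d\le1$ be a Lipschitz function on $\mathbb C^n$, let $u$ be holomorphic on $\{\mathsf d>0\}$, and let $Q$ be a second order operator with bounded coefficients. Then
$$|u|\le\mathsf d^{-j}\quad\Longrightarrow\quad|Qu|\le C(j+1)^2\,\mathsf d^{-j-2}.\tag{2.2}$$
To see this, apply Cauchy's inequality on a ball of radius $c\,\mathsf d/(j+2)$. On that ball $\mathsf d^{-j}$ grows by a factor of at most $e$.

### 2.3 Oscillatory integrals

**Lemma 3.**

(a) Let $p\ge1$. Then $[uv]_p\le C^p[u]_p[v]_p$. If $u\in\mathcal S(B)$, then $[u]_p\le C^pB$. If $d\Psi\in\mathcal S(1)$, then $[u\circ\Psi]_p\le C^p[u]_p$.

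(b) Let $u$ have compact support in $\mathbb R$ or in a covering space of $M$. Let $\phi$ be real, with $d\phi\in\mathcal S(1)$ and $|d\phi|\ge c$ on $\operatorname{supp}u$. Then
$$\Big|\int e^{i\phi/h}u\Big|\le(CKh)^K[u]_K\operatorname{vol}(\operatorname{supp}u).$$

(c) Let $\phi$ be real on a fixed ball about $0\in\mathbb R^{n-1}$, with $d\phi\in\mathcal S(1)$ and $\phi''\ge c$. Fix a sufficiently small $\varrho_0>0$, independent of $K$. Suppose $\phi$ has a critical point $w_c$ with $|w_c|<\varrho_0$. Then for $u\in\mathcal S(B)$,
$$\int e^{i\phi/h}\,\theta\Big(\frac{|w|^2}{\varrho_0^2}\Big)u\,dw=(2\pi ih)^{\frac{n-1}2}e^{i\phi(w_c)/h}\Big(\sum_{j=0}^Kh^jM_ju+O\big(B(CKh)^K\big)\Big).$$
The numbers $M_ju$ are independent of $h,K,\theta$ and depend smoothly on parameters. They satisfy $|M_ju|\le C^{j+1}j!\,B$ and $M_0u=u(w_c)\det\phi''(w_c)^{-1/2}$.

*Proof.* (a) In the smooth case these are the Leibniz and chain rules. In the analytic case, replace $u$ and $v$ by their Taylor polynomials of degree $p$ at the point considered. The polynomial of $u$ is bounded by $C^p[u]_p$ on the complex unit ball. All three claims follow from Cauchy's inequality.

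(b) Put $Zu=\operatorname{div}(u\nabla\phi/|\nabla\phi|^2)$. The integral equals $(ih)^K\int e^{i\phi/h}Z^Ku$, which settles the smooth case. In the analytic case, compute $Z^Ku$ at a point from the Taylor polynomial of $u$ of degree $K$. Use Cauchy's inequality on $K$ nested complex balls whose radii differ by $c/K$. Each application of $Z$ costs a factor $CK$.

(c) By Taylor's formula, $\phi(w)-\phi(w_c)=\frac12\langle\mathsf Q(w)(w-w_c),w-w_c\rangle$ with $\mathsf Q\ge c$. For small $\varrho_0$, the map $\zeta=\mathsf Q(w)^{1/2}(w-w_c)$ is a change of variables on $|w|<2\varrho_0$, with inverse in $\mathcal S(1)$.

Let $\tilde u(\zeta)$ be the new amplitude, including the cutoff and the Jacobian. By (a), $[\tilde u]_{3K}\le C^KB$. We have
$$\int e^{i|\zeta|^2/2h}\tilde u\,d\zeta=(2\pi ih)^{\frac{n-1}2}(e^{ih\Delta_\zeta/2}\tilde u)(0).$$
Expanding the Fourier multiplier gives $M_ju=(i\Delta_\zeta/2)^j\tilde u(0)/j!$. The cutoff equals $1$ near $w_c$, so $|M_ju|\le C^{j+1}B(2j)!/j!$, which gives the stated bound. The remainder is at most
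$$\frac{Ch^{K+1}}{(K+1)!}\|\Delta_\zeta^{K+1}\tilde u\|_{C^n}\le C^Kh^{K+1}\frac{(2K+2+n)!}{(K+1)!}B\le B(CKh)^K.\qquad∎$$

## 3. The Green function near the diagonal

Put $L_E=-\Delta_{g_E}-W^{-\frac{n+2}4}\Delta(W^{\frac{n-2}4})$. Then
$$P-E=h^2W^{\frac{n+2}4}(L_E-h^{-2})W^{-\frac{n-2}4}.$$
We recall Hadamard's construction [Hö, §17.4]. Let $v$ be $g_E$-normal coordinates on $X$ centred at $y$, and let $\Theta\,dv$ be the volume form of $g_E$. Define
$$u_0=\Theta^{-1/2},\qquad u_k(v)=-u_0(v)\int_0^1s^{k-1}(u_0^{-1}L_Eu_{k-1})(sv)\,ds,\tag{3.1}$$
$$F_k(r)=2(4\pi)^{-n/2}(r/2\kappa)^\nu\,\mathsf K_\nu(\kappa r),\qquad\nu=k+1-\tfrac n2,\quad\kappa=\tfrac1{ih},$$
where $\mathsf K_\nu$ is the modified Bessel function.

The radial function $F_k$ is the boundary value, from $\operatorname{Re}\kappa>0$, of the inverse Fourier transform of $k!(|\xi|^2+\kappa^2)^{-k-1}$. Thus $(-\Delta_v-h^{-2})F_0=\delta_0$, and for $k\ge1$,
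$$(-\Delta_v-h^{-2})F_k=kF_{k-1},\qquad\frac{\partial F_k}{\partial(r^2)}=-\tfrac14F_{k-1}.\tag{3.2}$$
Put
$$G_{\rm H}=h^{-2}(W(x)W(y))^{\frac{n-2}4}\sum_{k=0}^Ku_kF_k(r).$$
By (3.1) and (3.2) the sum telescopes when $P-E$ is applied in $x$:
$$(P-E)G_{\rm H}=\delta_y+W(x)^{\frac{n+2}4}W(y)^{\frac{n-2}4}(L_Eu_K)F_K(r).\tag{3.3}$$

We use two classical formulas for Bessel functions [Wa]. The power series of $J_{-\nu}$ gives
$$\frac{F_k-\bar F_k}{2\pi i}=(4\pi)^{-n/2}\sum_{l\ge0}\frac{(-r^2/4)^l\,h^{2(k+1-l)-n}}{l!\,\Gamma(\frac n2+l-k)}.\tag{3.4}$$
With $\nu_*=|\nu|-\frac12$, the integral representation of $\mathsf K_\nu$ gives
$$F_k=\frac{ih}2(2\pi ihr)^{-\frac{n-1}2}\Big(\frac{ihr}2\Big)^ke^{ir/h}\,\mathcal K_k\Big(\frac r{ih}\Big),\qquad\mathcal K_k(z)=\int_0^\infty\frac{e^{-s}s^{\nu_*}}{\Gamma(\nu_*+1)}\Big(1+\frac s{2z}\Big)^{\nu_*}ds.\tag{3.5}$$

Suppose $|\arg z|\le3\pi/4$ and $|z|\ge\max(1,\nu_*)$. For $0\le s'\le s$ we have $|1+s'/2z|^{\nu_*-j}\le2^{j+1}e^{s/2}$. Taylor's formula for the last factor in $\mathcal K_k$ therefore gives
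$$\Big|\mathcal K_k(z)-\sum_{l<j}e_{k,l}z^{-l}\Big|\le C^{k+j+1}j!\,|z|^{-j},\qquad e_{k,l}=\binom{\nu_*}l\frac{\Gamma(\nu_*+1+l)}{2^l\,\Gamma(\nu_*+1)},\tag{3.6}$$
and $|e_{k,l}|\le C^{k+l+1}l!$.

For $x\ne y$ in $X$, define
$$a_j=\tfrac12(W(x)W(y))^{\frac{n-2}4}r^{-\frac{n-1}2}\,i^j\sum_{k+l=j}2^{-k}r^{k-l}e_{k,l}u_k,\tag{3.7}$$
$$G_{\rm WKB}=\frac ih(2\pi ih)^{-\frac{n-1}2}e^{ir/h}\sum_{j=0}^Kh^ja_j.$$
In particular,
$$a_0=\tfrac12(W(x)W(y))^{\frac{n-2}4}J^{-1/2},\qquad J=r^{n-1}\Theta=|\det\mathsf B|.\tag{3.8}$$
Here $\mathsf B$ sends the initial derivative of a normal Jacobi field vanishing at $y$ to its value at $x$. By constancy of the Wronskian, $J$ and $a_0$ are symmetric in $x,y$.

**Lemma 4.** For a small fixed $r_0>0$ the following hold.

(a) $u_k\in\mathcal S(C^kk!)$ for $\ell\le4r_0$, and $a_k\in\mathcal S(C^kk!)$ for $r_0/2\le\ell\le4r_0$.

(b) $(P-E)G_{\rm H}-\delta_y$ is negligible for $\ell\le4r_0$, and $G_{\rm H}-G_{\rm WKB}$ is negligible for $r_0/2\le\ell\le4r_0$.

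(c) For all $x\neq y$, with derivatives in $x$ and $a_{-1}=0$,
$$(2\nabla r\cdot\nabla+\Delta r)a_k=i\Delta a_{k-1},\tag{3.9}$$
$$(P-E)G_{\rm WKB}=-i(2\pi ih)^{-\frac{n-1}2}h^{K+1}e^{ir/h}\Delta a_K.\tag{3.10}$$

*Proof.* (a) The smooth case follows from compactness of $M$. In the analytic case, $u_0^{\pm1}$ and the coefficients of $u_0^{-1}L_Eu_0$ are bounded and holomorphic on a fixed complex ball $|v|<\varrho$. They are also holomorphic in the parameters $(E,y)$.

Put $\mathsf d=1-|v|/\varrho$. We have $\mathsf d(sv)\ge\mathsf d(v)$ for $0\le s\le1$, and $\int_0^1s^{k-1}ds=1/k$. So (2.2) and (3.1) give $|u_k/u_0|\le C^kk!\,\mathsf d^{-2k}$ by induction. Choose $r_0$ so that $\ell\le4r_0$ implies $|v|<\varrho/2$. The bound on $a_k$ then follows from (3.7).

(b) Let $n\le k\le K$, $r\le5r_0$ and $z=r/(ih)$. Then
$$|z^{\nu_*}\mathcal K_k(z)|\le(2|z|)^{\nu_*}+\frac{\Gamma(2\nu_*+1)}{\Gamma(\nu_*+1)}\le C^kh^{-\nu_*},$$
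so $|F_k|\le C^kh^{k+(3-n)/2}$. The function $r^2$ is smooth across the diagonal. Hence (3.2), (3.3) and (a) give the first claim.

For the second, insert (3.6) with $j=K-k+1$ into (3.5), and use $k!\,j!\le(K+1)!$. Since (3.6) holds in a sector, Cauchy's inequality bounds the required derivatives of the remainder.

(c) Since $|\nabla r|^2=W$, for any $a$ we have
$$(P-E)(e^{ir/h}a)=-ih\,e^{ir/h}(2\nabla r\cdot\nabla+\Delta r-ih\Delta)a.$$
Fix $x\ne y$ and $K$. By (3.3), (3.5) and (3.6), $(P-E)G_{\rm WKB}=O(h^{K-N})$ as $h\to0$, with $N$ independent of $K$. As $K$ is arbitrary, comparing powers of $h$ gives (3.9). Then (3.10) follows. ∎

We also take $r_0$ so small that $8r_0$ is less than the injectivity radius of $(M,g_{E_0})$, and that $\tau\le1$ when $\ell\le4r_0$.

## 4. Uniform estimates along long geodesics

Fix $x_0,y_0\in X$ at distance $\ell\ge r_0/2$. Take $g_{E_0}$-Fermi coordinates $(s,w)\in\mathbb R\times\mathbb R^{n-1}$ along the complete geodesic through them, with $y_0=(0,0)$ and $x_0=(\ell,0)$. For small $|w|$, the coefficients of $g$ and $V$, and the changes to normal coordinates, are in $\mathcal S(1)$. This is uniform in the geodesic, because $M$ is compact.

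Let $(\sigma,\eta)$ be the dual variables, and put $z=(w,\eta)$. On the central orbit $\sigma=1$, $z=0$ and $\partial_\sigma H=2W$. So nearby we can solve $H=E$ as $\sigma=\sigma(E,s,z)$. Orbits of energy $E$, parametrized by $s$, satisfy
$$dz/ds=\Xi(E,s,z):=(-\partial_\eta\sigma,\partial_w\sigma).$$
We have $\Xi(E_0,s,0)=0$. The linearized equation $z'=\mathcal A(s)z$, where $\mathcal A=\partial_z\Xi(E_0,s,0)$, is the Jacobi equation.

**Lemma 5.** The operator $\mathcal Dz=(z'-\mathcal Az,\ w(0),\ w(\ell))$ is an isomorphism from $C^1([0,\ell])$ onto $C^0([0,\ell])\times\mathbb R^{2n-2}$, and $\|\mathcal D^{-1}\|\le C$.

*Proof.* It is injective because there are no conjugate points.

Consider a homogeneous solution with $w(0)=0$, and split it into stable and unstable parts, $z=z^-+z^+$. Transversality of the stable bundle to the vertical gives $|z^-(0)|\le C|z^+(0)|$. Hence on $[0,\ell]$,
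$$|z^+|\le C|z^+(\ell)|,\qquad|z^-|\le Ce^{-c\ell}|z^+(\ell)|.$$
Transversality of the unstable bundle gives $|z^+(\ell)|\le C|w(\ell)|+C|z^-(\ell)|$. Therefore $\sup|z|\le C|w(\ell)|$ for large $\ell$. For bounded $\ell\ge r_0/2$, the same bound follows from compactness and the absence of conjugate points. The roles of the two endpoints can be exchanged.

Now let $\Psi(s,t)$ be the propagator of the Jacobi equation, and let $\Pi^\mp$ be the stable and unstable projections. A solution of $z'-\mathcal Az=u$ is
$$\int_0^s\Psi(s,t)\Pi^-u(t)\,dt-\int_s^\ell\Psi(s,t)\Pi^+u(t)\,dt,$$
and it is bounded by $C\sup|u|$. Correct its boundary values by two homogeneous solutions of the kinds just estimated. The equation then bounds $z'$. ∎

**Proposition 6.** For $\ell\ge r_0/2$ we have $r\in\mathcal S(\ell)$ and $d_{x,y}r\in\mathcal S(1)$.

*Proof.* Write $y=(s_0,w_0)$, $x=(\ell+s_1,w_1)$ and $p=(E-E_0,s_0,w_0,s_1,w_1)$. Fix a smooth $\psi_0$ with $\psi_0(0)=1$ and $\psi_0=0$ on $[r_0/4,\infty)$. Put
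$$s(t)=t+s_0\psi_0(t)+s_1\psi_0(\ell-t),\qquad0\le t\le\ell,$$
and consider the boundary value problem
$$z'(t)=s'(t)\,\Xi(E,s(t),z(t)),\qquad w(0)=w_0,\quad w(\ell)=w_1.\tag{4.1}$$
At $p=0$ it has the solution $z=0$, with linearization $\mathcal D$.

Regard (4.1) as an equation for $(p,z)$ in a fixed ball, with $z\in C^1([0,\ell])$. All derivatives of the map defining it are bounded uniformly in $\ell$. In the analytic case this map is holomorphic and bounded on a fixed complex ball. By Lemma 5 and the implicit function theorem, there is a solution for $|p|<c$. As a function of $p$ it satisfies
$$z(t),\,z'(t)\in\mathcal S(1),\qquad|z(t)|\le C|p|,\tag{4.2}$$
uniformly in $t$.

For real $p$, the solution describes the $g_E$-geodesic from $y$ to $x$. Hence
$$r=\int_0^\ell(\sigma s'+\eta\cdot w')\,dt,\qquad d_xr=(\sigma,\eta)|_{t=\ell},\qquad d_yr=-(\sigma,\eta)|_{t=0}.$$
The proposition follows from (4.2), after shrinking $I$. ∎

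We record two consequences. First, $|\partial_E^2r|\le C\ell$ and $\tau\asymp\ell$, so after shrinking $I$,
$$\partial_Er\ge\tfrac34\tau\qquad(E\in I,\ \ell\ge r_0/2).\tag{4.3}$$

Second, for $\mu>0$ the matrix $\zeta=e^{\mu(\ell-t)}\partial_{w_1}z$ solves $\zeta'=(s'\partial_z\Xi-\mu)\zeta$. Its $w$-component is $0$ at $t=0$ and the identity at $t=\ell$. The operator of this linear problem differs from $\mathcal D$ by $O(|p|+\mu)$. For small fixed $\mu$ and small $p$ it is therefore uniformly invertible, and $\zeta\in\mathcal S(1)$. Thus
$$\partial_{w_1}z(t)\in\mathcal S(e^{-\mu(\ell-t)}).\tag{4.4}$$

**Proposition 7.** Write $a_0=e^\lambda$ and $a_k=a_0\tilde a_k$. For $\ell\ge r_0/2$,
$$\lambda\in\mathcal S(\ell),\qquad d_{x,y}\lambda\in\mathcal S(1),\qquad\tilde a_k\in\mathcal S\big(C^k(k+\ell)^k\big).$$

*Proof.* For $\ell\le4r_0$ this follows from Lemma 4 and (3.8). Assume $\ell\ge4r_0$.

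Let $(\nabla r)^s$ be the $s$-component of $\nabla_xr$. It is close to $W$, and so bounded away from zero. Put $Y=\nabla r/(\nabla r)^s=\partial_s+Y'\cdot\partial_w$. Equations (3.9) become
$$Y\lambda=q,\qquad Y\tilde a_k=Q\tilde a_{k-1},\qquad\text{where}\quad q=-\frac{\Delta r}{2(\nabla r)^s},\quad Q=\frac{i\,e^{-\lambda}\Delta e^\lambda}{2(\nabla r)^s}.$$
By Proposition 6, $Y'$ and $q$ are in $\mathcal S(1)$.

*Step 1: the leading amplitude.* The curves $(s(t),w(t))$ from (4.1) are integral curves of $Y$. So, for any function $u$,
$$u(x)=u(r_0,w(r_0))+\int_{r_0}^\ell(Yu)(s(t),w(t))\,s'(t)\,dt.\tag{4.5}$$
Take $u=\lambda$. Then (4.2) gives $\lambda\in\mathcal S(\ell)$. Differentiating in $w_1$ and using (4.4) gives $\partial_{w_1}\lambda\in\mathcal S(1)$. The equation $Y\lambda=q$ gives the same for $\partial_{s_1}\lambda$. By symmetry of $a_0$, also $d_y\lambda\in\mathcal S(1)$. In particular, the coefficients of $Q$ are in $\mathcal S(1)$.

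In the smooth case, (4.5) with $u=\tilde a_k$ now gives $\tilde a_k\in\mathcal S(\ell^k)$ by induction, with constants depending on $k$. This finishes that case. From here on the data are analytic.

*Step 2: straightening $Y$ on one segment.* Let $p'=(E-E_0,s_0,w_0)$ be complex and small. The coefficients of $Y$ and $Q$ are holomorphic and bounded on a tube
$$\{\operatorname{dist}(s,[r_0,\infty))<\varrho,\ |w|<\varrho\}\subset\mathbb C^n,$$
and $|Y'|\le C(|w|+|p'|)$ there.

Using (4.4), fix $L\geq1$ such that $|\partial_{w_1}w(t)|\le1/8$ whenever $\ell-t\ge L$. Put
$$t_j=r_0+jL,\qquad U=\{-\varrho/2<\operatorname{Re}s<5L,\ |\operatorname{Im}s|<\varrho/2\}.$$
Let $s\mapsto(t_j+s,\Phi_j(s,\omega))$ be the complex integral curve of $Y$ through $(t_j,\omega)$.

Choose $\varrho_1$ small, and then require $|p'|<\varrho_2$ with $\varrho_2\ll\varrho_1$. By Gronwall's lemma, $(s,\omega)\in U\times\{|\omega|<\varrho_1\}$ are holomorphic coordinates on part of the tube. The coordinate change and its inverse have derivatives up to order two bounded uniformly in $j$. In these coordinates $Y=\partial_s$, and $Q$ still has bounded coefficients.

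Let $\mathsf p$ be the Minkowski functional of the convex set $U$, and put
$$\mathsf d(s,\omega)=1-\mathsf p(s)-|\omega|/\varrho_1.$$
Let $\Omega_j$ be the part of the tube where $\mathsf d\ge1/4$. Since $\mathsf p\le1/5$ on $[0,L]$, the set $\Omega_j$ contains a complex ball of fixed radius about each point $(t,0)$ with $t_j\le t\le t_{j+1}$.

The key point is that $\Omega_j$ also contains the whole initial disc for the next segment:
$$\{t_{j+1}\}\times\{|w|<\varrho_1\}\subset\Omega_j.\tag{4.6}$$
To see this, apply (4.1) with $t_{j+1}$ in place of $\ell$, with $s_1=0$ and $|w_1|<\varrho_1$. By analytic continuation, its solution is an integral curve of $Y$ for complex parameters too. By (4.2) and the choice of $L$,
$$|\omega|=|w(t_j)|\le|w_1|/8+C\varrho_2<\varrho_1/2.$$
Since $\mathsf p(L)=1/5$, this proves (4.6).

*Step 3: the estimate on one segment.* Let $\mathcal I=\int_0^s$, taken along straight segments. Iterating the transport equations gives
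$$\tilde a_k=\sum_{l=0}^k(\mathcal IQ)^l\,[\tilde a_{k-l}(t_j,\cdot)],\tag{4.7}$$
where the data are regarded as functions independent of $s$. By homogeneity of $\mathsf p$,
$$|s|\int_0^1\mathsf d(us,\omega)^{-l-2}\,du\le\frac{|s|}{\mathsf p(s)}\,\frac{\mathsf d(s,\omega)^{-l-1}}{l+1},\qquad\frac{|s|}{\mathsf p(s)}\le\operatorname{diam}U.$$
Together with (2.2), this gives by induction
$$|(\mathcal IQ)^lu|\le C^l\,l!\,\mathsf d^{-l}\sup|u|$$
for bounded holomorphic $u$.

Put $m_{k,j}=\sup_{|w|<\varrho_1}|\tilde a_k(t_j,w)|$. By induction on $j$, (4.6) and (4.7) extend $\tilde a_k$ holomorphically to each $\Omega_j$. The extension is holomorphic in $p'$ as well, and
$$m_{k,j+1}\le\sup_{\Omega_j}|\tilde a_k|\le\sum_{l=0}^kC^l\,l!\,m_{k-l,j}.\tag{4.8}$$
The coefficient of the term $l=0$ is exactly $1$.

*Step 4: iteration.* Put $\mathcal N_j=\sum_k\epsilon^km_{k,j}/k!$. By Lemma 4, $\mathcal N_0\le C$ for $0<\epsilon\le\epsilon_0$, if $\epsilon_0$ is small. Since $l!(k-l)!\le k!$, (4.8) gives
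$$\mathcal N_{j+1}\le\sum_k\frac{\epsilon^k}{k!}\sup_{\Omega_j}|\tilde a_k|\le(1-C\epsilon)^{-1}\mathcal N_j.$$
Hence $|\tilde a_k|\le Ck!\,\epsilon^{-k}e^{C\epsilon\ell}$ on a fixed complex neighbourhood of $(E_0,x_0,y_0)$. For $k\ge1$, choose $\epsilon=\epsilon_0k/(k+\ell)$. This gives $|\tilde a_k|\le C^{k+1}(k+\ell)^k$. Finally, shrink $I$ so that $\delta<\varrho_2/2$. ∎

Since $(k+\ell)^k\le k!\,e^{k+\ell}$, Proposition 7 gives
$$a_k\in\mathcal S(C^kk!\,e^{\Lambda\ell}),\qquad\sum_{k\le K}h^ka_k\in\mathcal S(e^{\Lambda\ell}).\tag{4.9}$$
In the smooth case too, $\Lambda$ is independent of $k$ and of the number of derivatives, because derivatives of $e^\lambda$ cost only powers of $\ell$. For fixed real $E$, as functions of $(x,y)$, we have the sharper bound
$$a_k\in\mathcal S\big(a_0\,C^k(k+\ell)^k\big).\tag{4.10}$$

## 5. Geodesic loops

Let $\mathcal L$ be the quotient of $(\Gamma\setminus\{1\})\times X$ by the action $\alpha'\cdot(\alpha,y)=(\alpha'\alpha\alpha'^{-1},\alpha'y)$ of $\Gamma$. It is a covering space of $M$. For each $E\in I$, its points correspond to the nonconstant $g_E$-geodesic loops in $M$.

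A $\Gamma$-invariant function $u(x,y)$ defines the function $u(\alpha y,y)$ on $\mathcal L$. In this way we regard $\ell$ and $\tau$ as functions on $\mathcal L$, and we put $\phi(E,\cdot)=r(E,\alpha y,y)$. Its spatial differential $d\phi$ is in $\mathcal S(1)$ by Proposition 6. Balls in $X$ grow at most exponentially, so the number of loops with $\tau\le6T$ at any base point is at most $Ce^{\Lambda T}$. In particular,
$$\operatorname{vol}\{\tau\le6T\}\le Ce^{\Lambda T}.\tag{5.1}$$

The differential $d\phi$ is the final momentum of the loop minus its initial momentum. So the critical set $\mathcal C_E$ of $\phi(E,\cdot)$ is a disjoint union of circles, one for each closed orbit of positive period. Each circle runs once around the corresponding primitive orbit.

**Lemma 8.** At a point of $\mathcal C_E$, let $\mathsf H$ be the normal Hessian of $\phi$ in a $g_E$-orthonormal frame. Then $0<\mathsf H\le C$ and
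$$J\det\mathsf H=d_\gamma^{-2}.\tag{5.2}$$
For $E=E_0$ we have $\mathsf H\ge c$, uniformly in $\gamma$.

*Proof.* If $(\alpha,y_0)$ is critical, the geodesic through $y_0$ and $\alpha y_0$ is $\alpha$-invariant. So for every $y$ and $k\geq1$,
$$k\,r(\alpha y_0,y_0)=r(\alpha^ky_0,y_0)\le k\,r(\alpha y,y)+2r(y,y_0).$$
Letting $k\to\infty$ shows that $y_0$ is a minimum. Hence $\mathsf H\ge0$. The upper bound follows from $d\phi\in\mathcal S(1)$.

Write $\mathcal P_\gamma=\begin{pmatrix}\mathsf A&\mathsf B\\\mathsf C&\mathsf D\end{pmatrix}$ on normal Jacobi data $(w,\eta)$ at the base point. The Jacobi field with value $w$ at both ends has initial derivative $\eta=\mathsf B^{-1}(1-\mathsf A)w$. Its final derivative is $\eta+\mathsf Hw$. Thus
$$(\mathcal P_\gamma-1)\begin{pmatrix}1&0\\\mathsf B^{-1}(1-\mathsf A)&1\end{pmatrix}=\begin{pmatrix}0&\mathsf B\\\mathsf H&\mathsf D-1\end{pmatrix}.$$
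Taking determinants gives (5.2), and so $\mathsf H>0$.

The first column also gives $|w|\le\|(\mathcal P_\gamma-1)^{-1}\|\,|\mathsf Hw|$. Periods are bounded below, so Neumann series on the stable and unstable subspaces bound this inverse uniformly in $\gamma$. ∎

**Tubes.** By Lemma 8 and Proposition 6, every point of $\mathcal C_{E_0}$ has a Fermi chart $(s,w)$ of fixed size in which $\partial_w^2\phi\ge c$ for all $E\in I$. In this chart $\mathcal C_{E_0}=\{w=0\}$.

It follows that, for a small fixed $\varrho_0$, the tubes $U_\gamma=\{|w|<2\varrho_0\}$ around the circles of $\mathcal C_{E_0}$ are embedded and pairwise disjoint. Indeed, two short normal vectors with the same exponential have their base points in one such chart, so they coincide. We take $\varrho_0$ small enough for Lemma 3(c), and such that
$$|\tau-T_\gamma(E_0)|\le1/10\quad\text{on }U_\gamma.\tag{5.3}$$

**Away from the tubes.** After shrinking $I$,
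$$|d\phi(E,\cdot)|\ge c\quad\text{at distance at least }\varrho_0/2\text{ from }\mathcal C_{E_0}.\tag{5.4}$$
Since $\partial_Ed\phi$ is bounded, it suffices to prove this for $E=E_0$. For bounded $\ell$ it follows from compactness.

If $\ell$ is large and $|d\phi|$ is small at $(\alpha,y)$, the closing lemma gives a closed geodesic that $\epsilon$-shadows the loop. Its lift starts at a point $y'$ within $C\epsilon$ of $y$ and ends within $C\epsilon$ of $\alpha y$. For small $\epsilon$ it must end at $\alpha y'$. So $(\alpha,y')\in\mathcal C_{E_0}$, which proves (5.4).

**Continuation in $E$.** We have $\partial_w\phi(E,s,0)=O(|E-E_0|)$. So, after shrinking $I$, the function $w\mapsto\phi(E,s,w)$ has a unique critical point $w_c(E,s)$ in $U_\gamma$. It is smooth in $(E,s)$, and $|w_c|<\varrho_0/2$.

A minimum of $\phi$ on the circle $\{w=w_c\}$ belongs to $\mathcal C_E$. The circle of $\mathcal C_E$ through this point cannot leave $U_\gamma$, by (5.4). So it equals $\{w=w_c\}$. By (5.4) there are no other critical points. This proves the continuation statement of Theorem 1, and it gives
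$$\phi(E,s,w_c(E,s))=S_\gamma(E)\quad\text{for all }s.\tag{5.5}$$

## 6. Proof of Theorem 1

Write $\chi_t(E)=\chi(E)e^{-itE/h}$, where $|t|\le T$.

### Step 1. An approximate Green function on $M$

Let $\psi$ be a fixed smooth function of $\ell$, equal to $1$ for $\ell\le2r_0$ and to $0$ for $\ell\ge3r_0$. Put $\psi_T=\theta(\tau/3T)$. Define
$$G=\psi G_{\rm H}+(1-\psi)\psi_TG_{\rm WKB},\qquad\mathbf G_E(x,y)=\sum_{\alpha\in\Gamma}G(E,\alpha x,y).$$
The sum has at most $Ce^{\Lambda T}$ nonzero terms. We have $(P-E)G=\delta_y+R_1+R_2$, where
$$R_1=\psi\big((P-E)G_{\rm H}-\delta_y\big)+[P,\psi](G_{\rm H}-G_{\rm WKB})+(1-\psi)\psi_T(P-E)G_{\rm WKB},$$
$$R_2=[P,\psi_T]G_{\rm WKB}.$$
Let $\mathbf R_E$ be the sum of $R_1+R_2$ over $\Gamma$. We claim that, uniformly in $y$,
$$\int_0^\infty\Big\|\int\chi_t(E)e^{it'E/h}\,\mathbf R_E(\cdot,y)\,dE\Big\|_{C^{m_1}(M)}dt'\le\mathcal R.\tag{6.1}$$

The term $R_1$ is negligible by Lemma 4(b), (3.10) and (4.9). Integrating by parts twice in $E$ when $|t'-t|\ge1$ bounds its contribution to the integrand by $\mathcal R(1+|t'-t|)^{-2}$.

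The term $R_2$ is supported where $3T\le\tau\le6T$. As functions of $E$, it and its $x$-derivatives up to order $m_1$ have the form $e^{ir/h}u$ with $u\in\mathcal S(h^{-N}e^{\Lambda T})$. By (4.3) and Proposition 6, the phase
$$\frac{r+(t'-t)E}{t'+T}$$
has an $E$-derivative that is at least $1$ and lies in $\mathcal S(1)$. Apply Lemma 3(b) with $h/(t'+T)$ in place of $h$, and use (2.1). This bounds the contribution of $R_2$ by $\mathcal R(t'+T)^{-K}$, and (6.1) follows.

The same proof gives (6.1) for $\bar{\mathbf R}_E$ with the integral taken over $t'\le0$.

### Step 2. Comparison with the exact kernel

Put $u(t')=\int\chi_t(E)e^{it'E/h}\mathbf G_E(\cdot,y)\,dE$. In the sense of distributions on $M$,
$$\frac d{dt'}\big(e^{-it'P/h}u(t')\big)=-\frac ihe^{-it'P/h}\int\chi_te^{it'E/h}(\delta_y+\mathbf R_E)\,dE.$$
By the Riemann–Lebesgue lemma, $u(t')\to0$ in $L^1(M)\subset H^{-n}(M)$ as $t'\to\infty$. For fixed $h$, the propagator is uniformly bounded on $H^{-n}$. Therefore
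$$\int\chi_t\mathbf G_E\,dE=\frac ih\int_0^\infty e^{-it'P/h}\int\chi_te^{it'E/h}(\delta_y+\mathbf R_E)\,dE\,dt'.$$
Since $P$ has real coefficients, the same identity holds for $\bar{\mathbf G}_E$ and $\bar{\mathbf R}_E$, with $-\int_{-\infty}^0$ in place of $\int_0^\infty$.

Subtract the two identities. By Fourier inversion, the terms containing $\delta_y$ add up to $2\pi i\,\chi_t(P)\delta_y$. The propagator commutes with $P$, so by ellipticity its norm on $H^{m_1}$ is at most $Ch^{-m_1}$. By (6.1) and Sobolev embedding, the remaining terms have negligible $C^m$ norm.

The kernel $\mathbf G_E-\bar{\mathbf G}_E$ is smooth, by (3.4). Applying $A$ in $x$ and integrating over the diagonal gives
$$\operatorname{Tr}(A\chi_t(P))=\frac1{2\pi i}\int\chi_t(E)\int_M\big[A(\mathbf G_E-\bar{\mathbf G}_E)\big](y,y)\,dy\,dE+O(\mathcal R).\tag{6.2}$$

### Step 3. The Weyl term

For the term $\alpha=1$, use (3.4). On the diagonal, $A_j$ annihilates smooth multiples of $r^{2l}$ when $2l>j$. So this term contributes the density
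$$h^{-n}\sum_{k=0}^K\sum_{p=0}^mh^{2k+p}\omega_{k,p}(E),$$
where the $\omega_{k,p}$ are independent of $h$ and $K$. For $2l\le m$ we have $|\Gamma(\frac n2+l-k)|^{-1}\le C^{k+1}k!$. With Lemma 4(a), this gives $|\omega_{k,p}|\le C^{k+1}(k!)^2$.

Put $c_j=\sum_{2k+p=j}\omega_{k,p}$. Then $|c_j|\le C^{j+1}j!$, and the terms with $2k+p>K$ are negligible.

Only $k=0$ contributes to $c_0$. With $x'=W(y)^{-1/2}v$,
$$h^{-2}W(y)^{\frac{n-2}2}\,\frac{F_0-\bar F_0}{2\pi i}=(2\pi h)^{-n}\int e^{ix'\cdot\xi/h}\,\delta(|\xi|^2-W(y))\,d\xi.$$
The coordinates $x'$ are $g$-orthonormal at $y$. Applying $A$ at $x'=0$ gives the formula for $c_0$ in (1.1).

### Step 4. Orbits of positive period

The terms $\alpha\ne1$ of $\mathbf G_E$ contribute to (6.2) the quantity
$$\frac{(2\pi ih)^{-\frac{n-1}2}}{2\pi h}\int\chi_t(E)\int_{\mathcal L}e^{i\phi/h}\,b\,dy\,dE,\qquad b=e^{-ir/h}A\Big(e^{ir/h}\psi_T\sum_{k\le K}h^ka_k\Big).\tag{6.3}$$
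Write $e^{-ir/h}Ae^{ir/h}=\sum_{p=0}^mh^pA^{(p)}$. The $A^{(p)}$ are differential operators with coefficients in $\mathcal S(1)$, and $A^{(0)}=\sigma_A(x,d_xr)$. The amplitude $b$ is supported in $\{\tau\le6T\}$. By (4.9) and Lemma 3(a), $[b]_K\le C^Ke^{\Lambda T}$.

Put $\theta_\gamma=\theta(|w|^2/\varrho_0^2)$ on $U_\gamma$, extended by zero. We split (6.3) into three parts.

*The part with the factor $1-\sum_\gamma\theta_\gamma$.* This is negligible by (5.1), (5.4) and Lemma 3(b) on $\mathcal L$.

*The tubes with $T_\gamma(E_0)>2T$.* On these, (4.3) and (5.3) give $\partial_E\phi-t\ge T/4$. Apply Lemma 3(b) in $E$, with phase $(\phi-tE)/T$ and parameter $h/T$. By (2.1) and (5.1), their total contribution is negligible.

*The tubes with $T_\gamma(E_0)\le2T$.* On these $\tau<3T$, so $\psi_T=1$ nearby. Up to a negligible error,
$$b=\sum_{k\le K}h^kb_k,\qquad b_k=\sum_{p\le\min(k,m)}A^{(p)}a_{k-p}.$$
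The $b_k$ satisfy the bounds on $a_k$ in (4.9) and (4.10).

Write $dy=\mathsf j\,ds\,dw$. Apply Lemma 3(c) in $w$ to each $\mathsf jb_k$, for fixed real $E$ and $s$. By (5.5), the critical value is $S_\gamma(E)$. Define
$$c_{\gamma,j}(E)=\sum_{k+l=j}\oint M_l(\mathsf jb_k)\,ds,$$
where the integral is over the central circle of $U_\gamma$. This definition does not involve $h$, $K$ or $T$.

The terms with $k,l\le K<k+l$ are bounded, per unit length, by $Ce^{\Lambda T}(Ch)^{k+l}k!\,l!$. Their sum is negligible, and so are the remainders in Lemma 3(c). The tubes are disjoint and have fixed radius, so by (5.1) the total length of the circles is at most $Ce^{\Lambda T}$. Hence (6.3) equals
$$\frac1{2\pi h}\int\chi_t(E)\sum_{0<T_\gamma(E_0)\le2T}e^{iS_\gamma(E)/h}\sum_{j\le K}h^jc_{\gamma,j}(E)\,dE+O(\mathcal R).$$

We now check part (a) for these coefficients. By (3.8) and Lemma 8, $a_0\le Cd_\gamma$ on $\mathcal C_E\cap U_\gamma$. Since $d\lambda$ is bounded, the same holds on $U_\gamma$. The central circle has length at most $CT_\gamma^\#$. So (4.10) and Lemma 3(c) give
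$$|c_{\gamma,j}|\le T_\gamma^\#d_\gamma\sum_{k+l=j}C^{j+1}\,l!\,(k+T_\gamma)^k,$$
which implies (1.2).

The number $c_{\gamma,0}(E)$ is the leading stationary phase coefficient of a fixed integral. We may therefore compute it in $g_E$-Fermi coordinates along $\mathcal C_E\cap U_\gamma$. On that circle,
$$dy=W^{-n/2}\,ds\,dw,\qquad b_0=\tfrac12\sigma_AW^{\frac{n-2}2}J^{-1/2}.$$
Using (5.2) and $ds=2W\,dt$,
$$c_{\gamma,0}=\oint\frac{\sigma_A}{\sqrt{J\det\mathsf H}}\,\frac{ds}{2W}=d_\gamma\int_0^{T_\gamma^\#}\sigma_A\,dt.$$

### Step 5. Orbits of negative period

Let $\bar Au=\overline{A\bar u}$. This operator has principal symbol $\overline{\sigma_A(x,-\xi)}$. The contribution to (6.2) of the terms $\alpha\ne1$ of $\bar{\mathbf G}_E$ is the complex conjugate of (6.3), with $(A,\chi,t)$ replaced by $(\bar A,\bar\chi,-t)$.

To an orbit $\gamma=(x(t),\xi(t))$ of period $T_\gamma>0$, associate the orbit $\gamma'=(x(-t),-\xi(-t))$ with period $-T_\gamma$. This is a bijection onto the closed orbits of negative period, with $S_{\gamma'}=-S_\gamma$ and $d_{\gamma'}=d_\gamma$.

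Define $c_{\gamma',j}$ as the complex conjugate of the coefficient $c_{\gamma,j}$ for $\bar A$. These coefficients satisfy (1.1) and (1.2), and they give the remaining terms of $\rho_{K,T}$. Inserting Steps 3–5 into (6.2) proves (1.3). ∎
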